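# Testing Monotonicity on Every Poset with $n^{o(1)}$ Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many queries are needed to test whether a real-valued function on a known $n$-element poset is monotone or $\epsilon$-far from monotone. Sparse transitive-closure spanners give very efficient testers for special posets. For general posets, the best tester has been the $O(\sqrt{n/\epsilon})$-query tester of Fischer *et al.* (STOC, 2002), and Yoshida (2026) proved it nearly optimal among nonadaptive testers. We show that adaptivity removes the polynomial dependence on $n$.

**Testers.** For constant $\epsilon$, every poset has a tester with one-sided error that makes $n^{O(1/\log\log n)}$ queries. More generally, $n^{o(1)}$ queries suffice whenever $\epsilon=n^{-o(1)}$. The bound does not depend on the range of the function, and it is new even for Boolean functions. The proof combines the minimax theorem, correlation rounding, and a spectral argument about small sets.

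**Lower bounds.** Our tester uses few rounds of adaptivity, and it uses them optimally up to a constant factor in the exponent. For every $r\le\frac14\log\log n$, the worst-case query complexity of $r$-round testers is $n^{\Theta(1/r)}$.

**Applications.** The same subpolynomial bound holds for testing whether an assignment satisfies a known 2CNF formula, and whether a set is a vertex cover or a clique of a known graph.

## 1 Introduction

Let $(V,\preceq)$ be a poset with $n$ elements. A function $f:V\to\mathbb R$ is *monotone* if $f(x)\le f(y)$ whenever $x\preceq y$. It is *$\epsilon$-far* from monotone if it differs from every monotone function on at least $\epsilon n$ elements.

**Definition 1.1 (Monotonicity tester).** A *tester* for $(V,\preceq)$ is a randomized algorithm that knows the poset and $\epsilon$, and may query values of $f$. It must satisfy two requirements:

1. If $f$ is monotone, it accepts with probability at least $2/3$.
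2. If $f$ is $\epsilon$-far from monotone, it rejects with probability at least $2/3$.

It has *one-sided error* if it always accepts monotone functions. It is an *$r$-round* tester if it makes its queries in at most $r$ batches, each chosen using the answers to earlier batches. One-round testers are called *nonadaptive*.

Bhattacharyya, Grigorescu, Jung, Raskhodnikova and Woodruff [BGJRW08] related this problem to transitive-closure spanners. If the poset has a 2-TC-spanner with $s$ edges, then checking $O(s/(\epsilon n))$ random spanner edges is a valid test. This gives polylogarithmic testers for posets with sparse spanners. It gives nothing for a dense bipartite poset, which is its own only TC-spanner.

In this paper we ask how many queries are needed when the poset is arbitrary.

### 1.1 Related Work

**General posets.** Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld and Samorodnitsky [FLNRRS02] gave a nonadaptive tester with $O(\sqrt{n/\epsilon})$ queries for every poset. Using Ruzsa–Szemerédi graphs, they proved a nonadaptive lower bound of $n^{\Omega(1/\log\log n)}$, which holds for Boolean functions. They also showed that the Boolean problem is equivalent to testing 2CNF assignments, vertex covers and cliques.

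For real-valued functions, Yoshida [Yos26] recently raised the nonadaptive lower bound to $n^{1/2-\gamma}$, for every fixed $\gamma>0$ and small constant $\epsilon$.¹ That paper also gives better testers when the Hasse diagram or the transitive closure is sparse. We know of no earlier tester, adaptive or not, that makes $o(\sqrt n)$ queries on all posets.

**Adaptivity.** On the line, adaptive testers need $\Omega(\log n)$ queries [Fis04], which matches the nonadaptive upper bound. Adaptivity also fails to help for real-valued functions on hypergrids [CS14]. The general study of rounds of adaptivity in property testing is due to Canonne and Gur [CG17].

¹ As we recall, the first version of [Yos26] also announced an $\Omega(\sqrt n)$ bound for adaptive testers with one-sided error. We have not examined that argument. Such a bound is incompatible with Theorem 1.2. Our proofs use no result of [Yos26].

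### 1.2 Our Contributions

Table 1 summarizes our results.

| Testers | Previous work | This paper |
|---|---|---|
| nonadaptive, real-valued | $O(\sqrt n)$ [FLNRRS02], $\Omega(n^{1/2-\gamma})$ [Yos26] | |
| $r$ rounds, real-valued | $O(\sqrt n)$ | $n^{\Theta(1/r)}$ for $r\le\frac14\log\log n$ |
| adaptive, real-valued | $O(\sqrt n)$, $\Omega(\log n)$ [Fis04] | $n^{O(1/\log\log n)}$ |
| adaptive, Boolean or 2CNF | $O(\sqrt n)$ | $n^{O(1/\log\log n)}$ |

*Table 1: Worst-case query complexity over all $n$-element posets, for small constant $\epsilon$.*

**Testers for General Posets.** Our main result is the following.

**Theorem 1.2.** *For every integer $r\ge1$ and every $\epsilon\in(0,1]$, every $n$-element poset has an $r$-round monotonicity tester for real-valued functions that has one-sided error and makes*
$$O(n^{15/r})+(2/\epsilon)^{O(4^r)}$$
*queries. The implied constants are absolute.*

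**Corollary 1.3.** *Let $\Lambda=\log n/\log(2/\epsilon)$, and suppose $\Lambda\ge16$. Every $n$-element poset has a tester with one-sided error that makes $n^{O(1/\log\Lambda)}$ queries. This is $n^{O(1/\log\log n)}$ for constant $\epsilon$, and $n^{o(1)}$ for every $\epsilon=n^{-o(1)}$.*

Together with [Yos26], this shows that on some posets adaptivity reduces the query complexity from nearly $\sqrt n$ to $n^{o(1)}$.

These are bounds on queries only. The tester can be computed from the poset by solving a finite linear program, but we do not claim that it runs in polynomial time.

**Lower Bounds for Bounded Adaptivity.** The dependence on the number of rounds cannot be improved, apart from the constant in the exponent.

**Theorem 1.4.** *For every $m\ge1$ there is a poset with $n=8m^3$ elements on which, for every $r\ge 1$, every $r$-round tester for real-valued functions with $\epsilon=1/8$ makes $\Omega(n^{1/(6r+6)})$ queries. This holds even for two-sided error.*

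We do not know whether Corollary 1.3 is tight when the number of rounds is unlimited.

**Origin of the Techniques.** Two of our tools come from approximation algorithms for Unique Games and related problems.

- Conditioning on a few random variables makes most pairs of variables nearly independent. This is the correlation rounding of Barak, Raghavendra and Steurer [BRS11] and Raghavendra and Tan [RT12]. The passage from correlation along edges to correlation between random pairs, in graphs with few large eigenvalues, is also from [BRS11].
- A graph with many large eigenvalues has a small set that retains much of its edge weight. This is due to Arora, Barak and Steurer [ABS15]. Our version tracks all set sizes at once, as in the spectral profile method [GMT06].

We prove the forms we need. The new step is to apply them to the *posterior distribution of a hidden matching of violated pairs*, and to organize this as a recursive query algorithm.

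### 1.3 Applications

Call a nonempty set $\mathcal P\subseteq\Sigma^n$ *pairwise determined* if it has the following property. A partial assignment extends to a member of $\mathcal P$ whenever each of its restrictions to at most two coordinates does. Testers for $\mathcal P$ are defined as in Definition 1.1, with Hamming distance.

**Corollary 1.5.** *For every $r\ge1$, every pairwise determined $\mathcal P\subseteq\Sigma^n$ has an $r$-round tester that has one-sided error and makes $O((|\Sigma|n)^{15/r})+(2|\Sigma|/\epsilon)^{O(4^r)}$ queries.*

**2CNF Assignments.** The satisfying assignments of a satisfiable 2CNF formula are pairwise determined. Hence they can be tested with $n^{O(1/\log\log n)}$ queries for constant $\epsilon$. The vertex covers, independent sets and cliques of a known graph are special cases. In contrast, some 3CNF formulas require $\Omega(n)$ queries [BHR05].

**Lipschitz Functions.** TC-spanners have also been used to test the Lipschitz property [JR13]. The Lipschitz functions from the vertices of a known graph to $\{1,\dots,k\}$ are pairwise determined. They can therefore be tested on every graph with $n^{o(1)}$ queries whenever $k/\epsilon=n^{o(1)}$.

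*Organization.* Section 2 describes the tester and states the lemmas used in its analysis. Section 3 describes the lower bound. Appendix A derives the results of this section from Theorem 2.1. Appendix B proves Theorem 2.1, and Appendix C proves Theorem 1.4.

*Notation.* We write $[k]=\{1,\dots,k\}$, and $\log$ is to base 2. Entropy $H$ and mutual information $I$ use natural logarithms. We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $\|\cdot\|_F$ for the Frobenius norm. For matrices, $\langle A,B\rangle=\sum_{x,y}A(x,y)B(x,y)$.

An edge $(x,y)$ of a digraph is *violated* by $f$ if $f(x)>f(y)$. A *matching* is a set of edges with pairwise disjoint endpoints. An algorithm is *comparison-based* if it uses only the relative order of the values it has queried.

## 2 Overview of the Tester

If $f$ is $\epsilon$-far from monotone, then the transitive closure of the poset contains a matching of at least $\epsilon n/2$ violated edges (Fact A.1). So it suffices to solve the following search problem.

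**Theorem 2.1.** *Let $G=(V,E)$ be a directed acyclic graph on $n$ vertices, let $\epsilon\in(0,1]$, and let $r\ge1$ be an integer. Let $Q$ be the smallest even integer such that*
$$Q\ge n^{1/r}\qquad\text{and}\qquad Q\ge(2^{12}/\epsilon)^{4^{r-1}}.$$
*There is a randomized comparison-based algorithm with at most $r$ rounds and at most $Q^{15}$ queries that has the following guarantee. For every $f:V\to\mathbb R$ that violates a matching of at least $\epsilon n/2$ edges, it queries both endpoints of some violated edge with probability at least $2/3$.*

### 2.1 The Algorithm and its Motivation

By the minimax theorem, we may assume that $f$ and its violated matching are drawn from a known distribution. Let $W(x,y)$ be the probability that the edge $(x,y)$ is in the matching.

Suppose first that the values of $f$ were independent. Then an edge sampled according to $W$ would be violated with noticeable probability, and we could simply query it. So the difficult case is that values are strongly correlated along the edges of $W$.

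Querying random vertices, and conditioning on the answers, destroys the correlation between most *pairs* of vertices. Strong correlation along $W$ can survive this only if $W$ has many large singular values. In that case some much smaller set of vertices holds a substantial amount of the weight of $W$, and the algorithm moves into that set.

Each move lowers the density of the matching. We allow the density to fall from $\delta$ to $\delta^4$ each time the size bound on the set falls by a factor of $Q$. This is the source of the term $4^r$ in Theorem 1.2.

**Priors.** Fix a topological order of $G$, and use it to break ties between equal values of $f$. This turns $f$ into a linear order $\sqsubset$ on $V$. An edge $(x,y)$ is violated exactly when $y\sqsubset x$.

A *scenario* is a pair $(\sqsubset,M)$, where $\sqsubset$ is a linear order on $V$ and $M\subseteq E$ is a matching of edges that it violates. A *prior* is a probability distribution on scenarios. The algorithm observes $\sqsubset$ on the vertices it queries. It never observes $M$. We write $M[U]$ for the set of edges of $M$ with both endpoints in $U$.

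**Dense sets.** For $j\in[r]$, define
$$\delta_j=Q^{-4^{1-j}}.$$
Thus $\delta_1=1/Q$, $\ \delta_{j-1}=\delta_j^4$, and $\delta_j\le\delta_r\le\epsilon/2^{12}$.

**Definition 2.2.** A nonempty set $U\subseteq V$ is *$j$-dense* for a prior if $|U|\le Q^j$ and $\mathbb E\,|M[U]|\ge\delta_j|U|$.

**Bands.** To make the algorithm independent of the range of $f$, we compare values with randomly chosen vertices called *anchors*. The *band* $\beta(x)$ of a vertex $x$ is the number of anchors $a$ with $a\sqsubseteq x$, counted with multiplicity. Note that
$$y\sqsubset x\ \Longrightarrow\ \beta(y)\le\beta(x),\qquad\qquad \beta(y)<\beta(x)\ \Longrightarrow\ y\sqsubset x.\tag{1}$$

> **Search**$(\mathcal D,U,j)$, where $U$ is $j$-dense for the prior $\mathcal D$:
>
> 1. If $|U|\le Q^4$, query all of $U$ and stop.
> 2. Draw $Q^4$ anchors and $t$ samples from $U$, uniformly and independently, where $t<Q^{11}$ is given by Lemma 2.3. Query all of them in one round.
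> 3. Let $\mathcal D'$ be $\mathcal D$ conditioned on the *history*: the anchors, the samples, and the bands of the samples.
> 4. If some edge is violated with probability at least $1/Q$ under $\mathcal D'$, query its endpoints and stop.
> 5. If some set $U'\subseteq U$ is $i$-dense for $\mathcal D'$, for some $i<j$, run **Search**$(\mathcal D',U',i)$. Otherwise give up.

### 2.2 Analysis of One Round

Consider a call that passes step 1, and put $N=|U|$ and $\delta=\delta_j$. Since $Q^4<N\le Q^j$, we have $j\ge2$. It follows that
$$Q^{-1/4}\le\delta\le2^{-12},\qquad Q\ge2^{48}.\tag{2}$$

**Lemma 2.3 (Sampling Lemma).** *There is an integer $t<Q^{11}$ such that, with probability at least $\delta/2$ over the history, the posterior $\mathcal D'$ has the following properties.*

- (P1) $\ \mathbb E\,|M[U]|\ge\delta N/2$.
- (P2) $\ \mathbb E\,|\{x\in U:\beta(x)=b\}|\le N/Q^{3/2}$ *for every $b$.*
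- (P3) $\ \sum_{x,y\in U}I(\beta(x);\beta(y))\le N^2/Q^{10}$.

Fix a history with these properties. For the rest of this subsection, probabilities refer to $\mathcal D'$. Let $\eta=\delta/16$. For $x\in U$, define
$$\mathrm{hi}(x)=\max\{b:\Pr[\beta(x)\ge b]\ge\eta\},\qquad \mathrm{lo}(x)=\min\{b:\Pr[\beta(x)\le b]\ge\eta\}.$$
Call an edge $(x,y)$ inside $U$ *steep* if $\mathrm{hi}(x)>\mathrm{lo}(y)$. Define a matrix $W$, indexed by $U\times U$, by
$$W(x,y)=\begin{cases}\Pr[(x,y)\in M]&\text{if $(x,y)$ is a steep edge,}\\0&\text{otherwise.}\end{cases}$$

The next three lemmas assume that *no subset of $U$ is $i$-dense for $\mathcal D'$, for any $i<j$*.

**Lemma 2.4 (Steep Edge Lemma).** $\ \sum_{x,y}W(x,y)\ge\delta N/8$.

**Lemma 2.5 (Rank Lemma).** *All singular values of $W$ are at most $1$, and at most $Q^7$ of them are at least $\delta^4$.*

**Lemma 2.6 (Violation Lemma).** *Some steep edge is violated with probability at least $\delta^4\ge1/Q$.*

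So the algorithm does not give up in step 5 when (P1)–(P3) hold. The densities met along the recursion fall doubly exponentially, so their product is at least $Q^{-O(1)}$. Parallel repetition then gives Theorem 2.1.

## 3 Overview of the Lower Bound

The hard poset is bipartite. Each side is a planar grid, and the edges are translations by the points $(i,i^2)$ of a parabola. Because these points are in convex position, a linear function can violate the edges with one value $i=\theta$ while satisfying all others. These edges form a matching of linear size. Matchings that can be singled out by a function in this way are the basis of the nonadaptive lower bound in [Yos26].

We choose $\theta$ at random. A comparison between two values of $f$ reveals the sign of a polynomial in $\theta$ of degree at most two. Hence a round of $q$ queries splits the range of $\theta$ into only $O(q^2)$ intervals, and the tester must essentially locate $\theta$ to tell monotone functions from far ones. The Ramsey argument of Fischer [Fis04], in the form used for general domains in [CS14], reduces arbitrary testers to comparison-based ones.

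## A Missing Details from Section 1

### A.1 From Finding Violations to Testing

The following fact is standard; see [FLNRRS02].

**Fact A.1.** *If $f$ is $\epsilon$-far from monotone, then the digraph with edge set $\{(x,y):x\prec y\}$ contains a matching of at least $\epsilon n/2$ violated edges.*

*Proof.* Take a maximal matching of violated edges, and let $T$ be the set of unmatched vertices. Then $f$ is monotone on $T$. Define $g(v)=\max\{f(u):u\in T,\ u\preceq v\}$, with $g(v)=\min f$ if there is no such $u$. The function $g$ is monotone and agrees with $f$ on $T$. So at least $\epsilon n$ vertices are matched. ∎

*Proof of Theorem 1.2.* Run the algorithm of Theorem 2.1 on the digraph of Fact A.1, and reject exactly when a violated edge is found. Monotone functions are always accepted, and $\epsilon$-far functions are rejected with probability at least $2/3$. The number of queries is at most
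$$Q^{15}\le2^{15}\max\left\{n^{15/r},\ (2^{12}/\epsilon)^{15\cdot4^{r-1}}\right\}.\qquad∎$$

*Proof of Corollary 1.3.* Take $r=\lfloor\frac14\log\Lambda\rfloor\ge1$. Then $4^r\le\sqrt\Lambda$, so $(2/\epsilon)^{O(4^r)}=n^{O(1/\sqrt\Lambda)}$. Both terms in Theorem 1.2 are therefore $n^{O(1/\log\Lambda)}$. ∎

For constant $\epsilon$ and $r\le\frac14\log\log n$, the second term in Theorem 1.2 is $2^{O(\sqrt{\log n})}\le n^{O(1/r)}$. With Theorem 1.4, this gives the entry $n^{\Theta(1/r)}$ in Table 1.

### A.2 Pairwise Determined Properties

*Proof of Corollary 1.5.* Build a digraph on $[n]\times\Sigma\times\{0,1\}$. Include the edge from $(i,a,0)$ to $(i',a',1)$ if no member of $\mathcal P$ has both $a$ in position $i$ and $a'$ in position $i'$. We allow $i=i'$. For an input $u\in\Sigma^n$, set
$$f(i,a,0)=\mathbf 1[u_i=a],\qquad f(i,a,1)=\mathbf 1[u_i\ne a].$$
Each query to $f$ costs one query to $u$. The edge above is violated exactly when $u_i=a$ and $u_{i'}=a'$. So no edge is violated if $u\in\mathcal P$.

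Suppose $u$ is $\epsilon$-far from $\mathcal P$. Choose a maximal family of disjoint sets, each of one or two coordinates, on which $u$ does not extend to a member of $\mathcal P$. Since $\mathcal P$ is pairwise determined, the restriction of $u$ to the remaining coordinates does extend. Hence the family has at least $\epsilon n/2$ sets.

Each set gives a violated edge, and these edges form a matching. The digraph has $2|\Sigma|n$ vertices, so Theorem 2.1 applies with $\epsilon/(2|\Sigma|)$ in place of $\epsilon$. ∎

We now check the two examples of Section 1.3.

The solutions of a 2CNF formula are closed under coordinatewise majority. Consider a partial assignment on $k\ge3$ coordinates whose restrictions to at most two coordinates all extend. Choose three of its coordinates and omit each in turn. By induction on $k$, the three resulting assignments extend to solutions, and the majority of these solutions extends the original assignment.

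A partial Lipschitz function $g$ with values in $[k]$ extends by $v\mapsto\min\{k,\ \min_u(g(u)+\mathrm{dist}(u,v))\}$.

## B Analysis of the Tester

### B.1 Proof of the Sampling Lemma

Let $K=Q^4$ be the number of anchors, so that $K<N$.

**Property (P1).** The posterior expectation of $|M[U]|/N$ is a function of the history. It takes values in $[0,1/2]$, and its mean is at least $\delta$. If it is at least $\delta/2$ with probability $p$, then $\delta\le\delta/2+p/2$. So (P1) holds with probability at least $\delta$, for every choice of $t$.

**Property (P2).** Let $Z$ be the sum of the squared sizes of the bands in $U$. Equivalently, $Z$ counts the ordered pairs of vertices of $U$ that share a band.

Fix $\sqsubset$, and consider two vertices at distance $d\ge1$ in its restriction to $U$. They share a band with probability $(1-d/N)^K\le e^{-dK/N}$. Therefore
$$\mathbb E Z\le N+2N\sum_{d\ge1}e^{-dK/N}\le N+\frac{2N^2}{K}\le\frac{3N^2}{Q^4}.$$
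By Markov's inequality and (2), with probability at least $1-\delta/4$ the posterior expectation of $Z$ is at most $12N^2/(\delta Q^4)\le N^2/Q^3$. Every band has size at most $\sqrt Z$, so Jensen's inequality gives (P2).

**Property (P3).** Let $\mathcal H_t$ be the history with $t$ samples, and define
$$h_t=\frac1N\sum_{x\in U}H(\beta(x)\mid\mathcal H_t).$$
Then $0\le h_t\le\ln(K+1)$. The next sample is uniform in $U$ and independent of everything else, so
$$h_t-h_{t+1}=\frac1{N^2}\sum_{x,y\in U}I(\beta(x);\beta(y)\mid\mathcal H_t).$$
Summing over $t=0,\dots,Q^{11}-1$, we find a value of $t$ for which this difference is at most $\ln(K+1)/Q^{11}$. Fix this $t$.

By Markov's inequality, with probability at least $1-\delta/4$ the history satisfies
$$\frac1{N^2}\sum_{x,y\in U}I(\beta(x);\beta(y))\le\frac{4\ln(Q^4+1)}{\delta Q^{11}}\le\frac1{Q^{10}},$$
where the mutual information is computed under the posterior. The last step uses (2).

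All three properties hold together with probability at least $\delta-\delta/4-\delta/4=\delta/2$. ∎

### B.2 Proof of the Steep Edge Lemma

For each band index $b$, let
$$U_b=\big\{x\in U:\ b\in\{\mathrm{hi}(x),\mathrm{lo}(x)\}\ \text{ and }\ \Pr[\beta(x)=b]\ge\eta\big\}.$$
These sets are determined by the history, and each vertex lies in at most two of them. By (P2) and (2),
$$|U_b|\le\frac{N}{\eta Q^{3/2}}\le\frac{16N}{Q^{5/4}}\le\frac NQ\le Q^{j-1}.$$
No $U_b$ is $(j-1)$-dense. Hence
$$\sum_b\mathbb E\,|M[U_b]|\le\delta^4\sum_b|U_b|\le2\delta^4N\le\delta N/8.\tag{3}$$

Call a vertex $x\in U$ *unusual* in a scenario if one of the following occurs:

- $\beta(x)>\mathrm{hi}(x)$;
- $\beta(x)<\mathrm{lo}(x)$;
- $\beta(x)=b$ for some $b\in\{\mathrm{hi}(x),\mathrm{lo}(x)\}$ with $x\notin U_b$.

The first two events have probability less than $\eta$ each, and the third has probability less than $2\eta$. Since $M$ is a matching, the expected number of edges of $M[U]$ with an unusual endpoint is at most $4\eta N=\delta N/4$.

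Let $(x,y)\in M[U]$ have no unusual endpoint. This edge is violated, so (1) gives
$$\mathrm{hi}(x)\ge\beta(x)\ge\beta(y)\ge\mathrm{lo}(y).$$
If the edge is not steep, then all four numbers equal some $b$, and both endpoints lie in $U_b$.

By (P1) and (3), the expected number of steep edges in $M[U]$ is therefore at least
$$\frac{\delta N}2-\frac{\delta N}4-\frac{\delta N}8=\frac{\delta N}8.\qquad∎$$

### B.3 Proof of the Rank Lemma

We first show that a matrix with no small dense set spreads out every concentrated vector.

**Claim B.1.** *Let $S$ be a symmetric nonnegative matrix with row sums at most $1$. Let $\alpha>0$, and let $m$ be a positive even integer. Suppose that $\mathbf 1_A^{\mathsf T}S\mathbf 1_A\le\alpha|A|$ for every set $A$ with $|A|\le m$. Then every nonnegative vector $p$ with $\|p\|_1\le1$ satisfies*
$$\|Sp\|^2\le\max\{36\alpha\|p\|^2,\ 8/m\}.$$

*Proof.* First let $z$ be a nonnegative vector with at most $m$ nonzero entries. By the AM–GM inequality,
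$$z_xz_y\le\frac{\sqrt\alpha}2\max(z_x^2,z_y^2)+\frac1{2\sqrt\alpha}\min(z_x^2,z_y^2).$$
The bound on the row sums gives $\sum_{x,y}S(x,y)\max(z_x^2,z_y^2)\le2\|z\|^2$. With $A_\tau=\{x:z_x^2>\tau\}$, we also have
$$\sum_{x,y}S(x,y)\min(z_x^2,z_y^2)=\int_0^\infty\mathbf 1_{A_\tau}^{\mathsf T}S\mathbf 1_{A_\tau}\,d\tau\le\alpha\int_0^\infty|A_\tau|\,d\tau=\alpha\|z\|^2.$$
Hence
$$z^{\mathsf T}Sz\le\tfrac32\sqrt\alpha\,\|z\|^2.\tag{4}$$

Now let $q=Sp$, so that $q$ is nonnegative and $\|q\|_1\le1$. We may assume $\|q\|^2>8/m$. Obtain $p'$ and $q'$ from $p$ and $q$ by keeping the $m/2$ largest entries and setting the rest to zero. Every discarded entry is at most $2/m$. Therefore
$$\|q\|^2=q^{\mathsf T}Sp=q'^{\mathsf T}Sp'+(q-q')^{\mathsf T}Sp+(Sq')^{\mathsf T}(p-p')\le q'^{\mathsf T}Sp'+\frac4m.$$

Apply (4) to $z=p'/\|p\|+q'/\|q\|$, which has at most $m$ nonzero entries and norm at most $2$. All terms in the expansion of $z^{\mathsf T}Sz$ are nonnegative, so
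$$\frac{2\,q'^{\mathsf T}Sp'}{\|p\|\,\|q\|}\le z^{\mathsf T}Sz\le6\sqrt\alpha.$$
Since $4/m<\|q\|^2/2$, we obtain $\|q\|^2/2\le3\sqrt\alpha\,\|p\|\,\|q\|$. That is, $\|q\|^2\le36\alpha\|p\|^2$. ∎

*Proof of Lemma 2.5.* Let $S=W+W^{\mathsf T}$. Each vertex is in at most one edge of $M$, so the row sums of $S$ are at most $1$. In particular, the row and column sums of $W$ are at most $1$, and hence $\|W\|\le1$.

Fix $i<j$. No subset of $U$ is $i$-dense, so every $A\subseteq U$ with $|A|\le Q^i$ satisfies
$$\mathbf 1_A^{\mathsf T}S\mathbf 1_A\le2\,\mathbb E\,|M[A]|\le2\delta_i|A|.$$
Since $\delta_i\le\delta^4\le2^{-48}$, we have $72\delta_i\le\sqrt{\delta_i}$. Claim B.1 then gives
$$\|Sp\|^2\le\max\left\{\sqrt{\delta_i}\,\|p\|^2,\ 8/Q^i\right\}$$
for every nonnegative $p$ with $\|p\|_1\le1$. Multiplication by $S$ preserves both conditions on $p$.

By the definition of $\delta_i$, we have $(\sqrt{\delta_i})^{2\cdot4^{i-1}}=1/Q$. So if $\|p\|^2\le8/Q^{i-1}$, then $2\cdot4^{i-1}$ multiplications by $S$ bring the squared norm down to at most $8/Q^i$.

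Start from a standard basis vector $e_x$, and apply this for $i=1,\dots,j-1$ in turn. The total number of multiplications is
$$k=\sum_{i=1}^{j-1}2\cdot4^{i-1}\le\tfrac23\cdot4^{j-1},$$
and we get $\|S^ke_x\|^2\le8/Q^{j-1}$ for every $x\in U$.

Both $W$ and $W^{\mathsf T}$ are nonnegative and at most $S$ entrywise. So the singular values $\sigma_1,\sigma_2,\dots$ of $W$ satisfy
$$\sum_\ell\sigma_\ell^{2k}=\operatorname{tr}\big((WW^{\mathsf T})^k\big)\le\operatorname{tr}(S^{2k})=\sum_{x\in U}\|S^ke_x\|^2\le\frac{8N}{Q^{j-1}}\le8Q.$$
Finally, $\delta^{4^{j-1}}=1/Q$ gives $\delta^{-k}\le Q^{2/3}$. The number of singular values that are at least $\delta^4$ is thus at most
$$8Q\,\delta^{-8k}\le8Q^{19/3}\le Q^7.\qquad∎$$

### B.4 Proof of the Violation Lemma

Define random vectors $X,Y\in\{0,1\}^U$ by
$$X_x=\mathbf 1[\beta(x)\ge\mathrm{hi}(x)],\qquad Y_y=\mathbf 1[\beta(y)\le\mathrm{lo}(y)].$$
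Every entry has mean at least $\eta$. If $(x,y)$ is steep and $X_x=Y_y=1$, then $\beta(x)>\beta(y)$, and the edge is violated by (1).

Let $C(x,y)=\operatorname{Cov}(X_x,Y_y)$. By Lemma 2.4,
$$\sum_{x,y}W(x,y)\,\mathbb E[X_xY_y]\ \ge\ \eta^2\cdot\frac{\delta N}8-|\langle W,C\rangle|\ =\ \frac{\delta^3N}{2^{11}}-|\langle W,C\rangle|.\tag{5}$$

Using the singular value decomposition, write $W=W_1+W_2$. Here $W_1$ contains the terms with singular value at least $\delta^4$, and $\|W_2\|\le\delta^4$. We bound the two contributions separately.

**Large singular values.** Lemma 2.5 gives $\|W_1\|_F\le Q^{7/2}$. The quantity $|C(x,y)|$ is at most the total variation distance between the joint law of $(\beta(x),\beta(y))$ and the product of its marginals. By Pinsker's inequality, $C(x,y)^2\le I(\beta(x);\beta(y))/2$. So (P3) gives $\|C\|_F\le N/Q^5$, and by (2),
$$|\langle W_1,C\rangle|\le\frac N{Q^{3/2}}\le\frac{\delta^4N}4.$$

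**Small singular values.** Let $\bar X=X-\mathbb EX$ and $\bar Y=Y-\mathbb EY$. Each entry has variance at most $1/4$. By the Cauchy–Schwarz inequality,
$$|\langle W_2,C\rangle|=\big|\mathbb E[\bar X^{\mathsf T}W_2\bar Y]\big|\le\delta^4\sqrt{\mathbb E\|\bar X\|^2\;\mathbb E\|\bar Y\|^2}\le\frac{\delta^4N}4.$$

Since $\delta\le2^{-12}$, the right side of (5) is at least $2\delta^4N-\delta^4N/2\ge\delta^4N$. The entries of $W$ sum to at most $N$. Hence some steep edge has $\mathbb E[X_xY_y]\ge\delta^4$, and this edge is violated with at least that probability. ∎

### B.5 Proof of Theorem 2.1

Say that an algorithm *succeeds* if it queries both endpoints of a violated edge.

**Claim B.2.** *If $U$ is $j$-dense for $\mathcal D$, then **Search**$(\mathcal D,U,j)$ uses at most $j$ rounds, with at most $Q^{12}$ queries in each. On a scenario drawn from $\mathcal D$, it succeeds with probability at least*
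$$p_j=\frac1Q\prod_{i=2}^j\frac{\delta_i}2\ \ge\ Q^{-2}.$$

*Proof.* Since $\delta_i/2\ge\delta_i^2$, the product is at least $Q^{-2(1/4+1/16+\cdots)}=Q^{-2/3}$. This proves the displayed inequality. A round makes at most $Q^4+Q^{11}\le Q^{12}$ queries. For the remaining assertions we use induction on $j$.

Suppose the algorithm stops in step 1, as it always does when $j=1$. It uses one round, and it succeeds whenever $M[U]\ne\emptyset$. This has probability at least $\mathbb E|M[U]|/|U|\ge\delta_j\ge1/Q\ge p_j$.

Otherwise, step 2 uses one round. With probability at least $\delta_j/2$, the history satisfies (P1)–(P3). For such a history, Lemma 2.6 shows that either the edge sought in step 4 or the set sought in step 5 exists.

Conditioned on the history, the scenario is distributed according to $\mathcal D'$. If step 4 applies, it uses one more round and succeeds with probability at least $1/Q\ge p_{j-1}$. If step 5 applies, then by induction it uses at most $i\le j-1$ more rounds and succeeds with probability at least $p_i\ge p_{j-1}$. The overall success probability is at least $(\delta_j/2)\,p_{j-1}=p_j$. ∎

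Let $\mathcal F$ be the set of linear orders on $V$ that violate a matching of at least $\epsilon n/2$ edges. Fix one such matching for each order in $\mathcal F$. Every distribution on $\mathcal F$ is then a prior. The set $V$ is $r$-dense for this prior, because $n\le Q^r$ and $\delta_r\le\epsilon/2$.

Consider the zero-sum game in which one player picks an order in $\mathcal F$. The other player picks a deterministic comparison-based algorithm with at most $r$ rounds and at most $Q^{12}$ queries per round, and wins if it succeeds. Both players have finitely many strategies.

By Claim B.2, after fixing the coins of **Search**, every distribution on $\mathcal F$ has a response that succeeds with probability at least $Q^{-2}$. By the minimax theorem, a single randomized algorithm succeeds with probability at least $Q^{-2}$ on *every* order in $\mathcal F$.

Run $2Q^2$ independent copies of this algorithm in parallel. Some copy succeeds with probability at least $1-e^{-2}>2/3$. There are at most $r$ rounds, and at most $2rQ^{14}\le Q^{15}$ queries. ∎

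## C Lower Bound for $r$-Round Testers

This section proves Theorem 1.4.

**The poset.** Let $L$ and $R$ be disjoint copies of $[2m]\times[2m^2]$, so that $n=8m^3$. For each $i\in[m]$, put $(y,z)\in L$ below $(y+i,z+i^2)\in R$ whenever the latter point exists. There are no other relations.

**The functions.** For $\theta\in[m]$ and $\sigma\in\{+1,-1\}$, define
$$f_{\theta,\sigma}(y,z)=\begin{cases}z-2\theta y&\text{on }L,\\ z-2\theta y+\theta^2+\sigma/2&\text{on }R.\end{cases}$$
Along an edge with parameter $i$, the value increases by $(i-\theta)^2+\sigma/2$. Hence $f_{\theta,+1}$ is monotone.

The function $f_{\theta,-1}$ violates every edge with $i=\theta$. Those that start in $[m]\times[m^2]$ form a matching of size $m^3=n/8$. So $f_{\theta,-1}$ is $1/8$-far from monotone.

**Claim C.1.** *If there is an $r$-round tester with $q$ queries for $\epsilon=1/8$, then there is a randomized comparison-based algorithm with $r$ rounds and $q$ queries such that, for every $\theta$, it accepts $f_{\theta,+1}$ with probability at least $1/4$ more than it accepts $f_{\theta,-1}$.*

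*Proof.* Describe the tester by the distribution of its next move after each history. A move is a batch of queries or a verdict, so there are at most $2^n+2$ moves.

Let $T\subseteq\mathbb N$ have size $k\le q$, and consider the histories whose set of observed values is exactly $T$. Each is specified by the batches queried so far and the relative order of the answers. So the tester's behavior on these histories is a finite table of probabilities, whose index set depends only on $k$. Color $T$ by this table, with entries rounded to multiples of a small number $\gamma>0$.

Apply the infinite Ramsey theorem for $k=1,\dots,q$ in turn. We obtain an infinite set $J\subseteq\mathbb N$ in which, for each $k$, all $k$-element subsets have the same color.

The comparison-based algorithm, after seeing $k$ distinct values, moves according to the table of the $k$ smallest elements of $J$. A run has at most $r+1$ moves. So for small enough $\gamma$, its acceptance probability is within $1/24$ of the tester's on every function with values in $J$.

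Composing $f_{\theta,\sigma}$ with a strictly increasing map from its range into $J$ changes no comparison, and so changes no violated edge. The gap in acceptance probabilities is therefore at least $1/3-2/24=1/4$. ∎

By averaging, some deterministic comparison-based algorithm with $r$ rounds and $q$ queries gives different verdicts on $f_{\theta,+1}$ and $f_{\theta,-1}$ for at least $m/4$ values of $\theta$. We bound the number of such values from above.

For any two points, the difference of their values under $f_{\theta,+1}$ is a polynomial in $\theta$ of degree at most two. For a set of at most $q$ points, the nonzero polynomials of this kind have at most $q^2$ real roots in total. These roots cut the real line into at most $2q^2+1\le3q^2$ pieces, and all comparisons among the points are constant on each piece.

By induction on the rounds, $[m]$ splits into at most $(3q^2)^r$ classes such that the entire run on $f_{\theta,+1}$ is the same for all $\theta$ in a class.

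Fix a class, and with it the set of queried points. Changing $\sigma$ can affect only a comparison between a point of $L$ and a point of $R$. The difference of their values is $D(\theta)+\sigma/2$, where $D$ is a monic quadratic with integer coefficients. Its sign depends on $\sigma$ only if $D(\theta)=0$.

Thus at most $q^2$ values of $\theta$ in the class change any comparison among the queried points. For every other $\theta$ in the class, the runs on $f_{\theta,+1}$ and $f_{\theta,-1}$ coincide. It follows that
$$m/4\le q^2(3q^2)^r\le(3q^2)^{r+1}.$$
Since $m=n^{1/3}/2$, we conclude that $q=\Omega(n^{1/(6r+6)})$. ∎
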